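\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{assu}{Assumption}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\on}{\operatorname}

\title[A Torelli theorem for classical periods]{A Torelli theorem for classical periods and Hilbert series of Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a Laurent polynomial with nonnegative coefficients whose exponents generate the lattice as a semigroup. We prove that the classical period of $f$ is a complete invariant of its restriction to the positive orthant, up to volume-preserving analytic diffeomorphisms. There are three applications. (1) The period determines, by an explicit formula, the Ehrhart series of the polar of the Newton polytope. (2) The quantum period determines the anticanonical Hilbert series among all Fano varieties that have such a mirror or satisfy Gamma conjecture I. (3) For a Fano manifold satisfying Gamma conjecture I, every such Laurent polynomial with the correct period has the correct Ehrhart series.
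\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Laurent polynomial $f$ is mirror to a Fano variety $X$ when the constant terms of the powers of $f$ (the classical period) agree with certain genus zero Gromov--Witten invariants of $X$ (the regularized quantum period). The first such identities go back to Givental \cite{Giv}. Tseng and You \cite{TY} proved one for potentials defined by invariants of multi-root stacks, and Johnston \cite{Joh} proved one for intrinsic mirrors. These identities matter because the Fano search program \cite{CCGGK}, \cite{CKPT} uses the period to label Fano varieties. Birational geometers label the same varieties by their dimension, degree and Hilbert series. In this paper we show how to compute the second label from the first.

Let $n\geq 2$ and let
\[
f=\sum_{m\in A}a_my^m,\qquad A\subset\Z^n\ \text{finite},\qquad y=(y_1,\ldots,y_n).
\]
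We call $f$ \emph{positive} if all $a_m>0$, the set $A$ generates the group $\Z^n$, and the origin is in the interior of the Newton polytope $P$. No nondegeneracy along the faces of $P$ is assumed; mirrors of non-toric Fano varieties are usually degenerate. The \emph{classical period} of $f$ is the sequence
\[
c_d(f):=\text{constant term of }f^d,\qquad d\geq0.
\]
Put $\psi(x):=\max_{m\in P}\langle m,x\rangle$. The polar polytope and its Ehrhart function are
\[
P^\circ:=\{x\in\R^n\mid \psi(x)\leq1\},\qquad E_f(k):=\#(kP^\circ\cap\Z^n).
\]
In Section \ref{sec:torelli} we determine exactly when two positive Laurent polynomials have the same period. This has the following applications.
\begin{itemize}
\item The period determines $E_f$, although it does not determine $P$.
\item In two large classes of Fano varieties, taken together, the quantum period determines $h^0(X,-kK_X)$ for every $k$.
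\item In the second class, equality of periods alone forces the equality of Hilbert series that a toric degeneration would give.
\end{itemize}

\subsection{The Torelli theorem}

Let $\Omega:=d\log y_1\wedge\cdots\wedge d\log y_n$. The \emph{volume function} of $f$ is
\[
V_f(w):=\int_{\{y\in\R_{>0}^n\mid f(y)\leq w\}}\Omega .
\]

\begin{thm}\label{thm:torelli}
Let $f$ and $g$ be positive Laurent polynomials in $n$ and $n'$ variables. The following are equivalent.
\begin{enumerate}
\item $c_d(f)=c_d(g)$ for all $d$.
\item $V_f=V_g$.
\item $n=n'$, and there is a real-analytic diffeomorphism $\phi$ of $\R_{>0}^n$ with $\phi^*\Omega=\Omega$ and $g\circ\phi=f$.
\end{enumerate}
\end{thm}

The standard way to produce Laurent polynomials with the same period is mutation \cite{ACGK}, and a mutation with a positive factor is a map as in (3). Whether periods determine mutation classes is a basic question of the Fano search program; see \cite{ACC} for surfaces. Theorem \ref{thm:torelli} answers its real-analytic version in every dimension. We do not claim that $\phi$ can be chosen birational.

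\subsection{Ehrhart series}

The function $V_f$ has a multivalued analytic continuation. Let $M$ be continuation around a large circle, and let $L$ be continuation around the minimum value of $f$ on $\R^n_{>0}$. The loops are specified in Section \ref{sec:recipe}.

\begin{thm}\label{thm:ehrhart}
Let $f$ be a positive Laurent polynomial. For every $k\geq1$,
\begin{equation}\label{eq:main}
E_f(k)-E_f(k-1)=\pm\lim_{w\to+\infty}\frac{\big((L-1)M^kV_f\big)(w)}{V_f(w)},
\end{equation}
with a sign independent of $k$. In particular, positive Laurent polynomials with the same classical period have the same function $E_f$.
\end{thm}

In probabilistic terms, the return probabilities of an irreducible random walk on $\Z^n$ with finitely many steps determine the Ehrhart series of the polar of the convex hull of the steps. The theorem fails if negative coefficients are allowed, or if $A$ generates a proper sublattice (Example \ref{ex:sharp}).

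Akhtar--Coates--Galkin--Kasprzyk \cite{ACGK} showed that mutations preserve both the period and $E_f$. Theorem \ref{thm:ehrhart} needs no algebraic map between the two tori. That the period determines $n$ is a consequence of the classical local limit theorem. Asymptotics of this kind were applied to Fano varieties in \cite{GI}, \cite{CKV} and \cite{LKH}. We are not aware of an earlier general result recovering even the volume of $P^\circ$ from the period.

\begin{rmk}
Several ingredients come from earlier work. The minimum of $f$ is Galkin's conifold point \cite{Gal}. The positive orthant plays the role of the structure sheaf, and its intersections with its monodromy images count sections of line bundles \cite{Ab}, \cite{Ir}. The cycles in Section \ref{sec:infinity} are a version of the phase-shifted cycles of \cite{AGIS}. Van Enckevort and van Straten \cite{ES} used numerical monodromy to predict Chern numbers of Calabi--Yau threefolds.

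The difficulty here is that the period sees only a subquotient of the homology of the fibers of $f$, and does not come with an intersection form. Proposition \ref{prop:large} recovers the intersection numbers we need from the growth of functions.
\end{rmk}

\subsection{Quantum periods and Hilbert series}

A Fano variety will be a complex projective variety of dimension at least two with klt singularities and ample $-K_X$. For smooth $X$, the regularized quantum period is the sequence
\[
c_0(X):=1,\quad c_1(X):=0,\quad c_d(X):=d!\sum_{-K_X\cdot\beta=d}\big\langle\tau_{d-2}([pt])\big\rangle^X_{0,1,\beta}\quad(d\geq2).
\]
For $X$ with quotient singularities one uses orbifold invariants. We consider two assumptions.

\begin{assu}\label{assu:mirror}
There is a positive Laurent polynomial $f$ with $c_d(f)=c_d(X)$ for all $d$. Its Newton polytope $P$ has primitive vertices, and $X$ admits a $\mathbb Q$-Gorenstein degeneration to the toric variety $X_P$ of the spanning fan of $P$.
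\end{assu}

\begin{assu}\label{assu:gamma}
The variety $X$ is smooth and satisfies Property $\mathcal O$ and Gamma conjecture I of \cite{GGI}. These are recalled in Section \ref{sec:gamma}.
\end{assu}

Assumption \ref{assu:mirror} consists of the period and toric conditions of the Fano search program \cite{CKPT}, \cite{Prz}, for a positive polynomial. It holds for toric Fano manifolds \cite{Giv} and for Fano complete intersections in projective space \cite{ILP}. Assumption \ref{assu:gamma} does not refer to a mirror. It holds for Grassmannians \cite{GGI} and for Fano threefolds of Picard rank one \cite{GZ}, and it fails for some toric Fano manifolds \cite{GHIKLS}.

\begin{thm}\label{thm:fano}
Let $X$ and $X'$ be Fano varieties, each satisfying Assumption \ref{assu:mirror} or Assumption \ref{assu:gamma}. If they have the same quantum period, then
\[
h^0(X,-kK_X)=h^0(X',-kK_{X'})\qquad\text{for all }k\geq0.
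\]
In particular they have the same dimension and anticanonical degree. If they are terminal threefolds, they have the same basket of singularities.
\end{thm}

\begin{thm}\label{thm:toric}
Let $X$ satisfy Assumption \ref{assu:gamma}, and let $f$ be any positive Laurent polynomial with $c_d(f)=c_d(X)$ for all $d$. Then $f$ has $\dim X$ variables, and $E_f(k)=h^0(X,-kK_X)$ for all $k\geq0$.
\end{thm}

\begin{rmk}
Theorems \ref{thm:torelli} and \ref{thm:ehrhart} are unconditional. We expect Theorem \ref{thm:fano} to hold for all Fano manifolds, but we do not prove it for those satisfying neither assumption.
\end{rmk}

\section{Preliminary on periods}

\subsection{Cycles and integrals}

Let $f$ be positive and put $F(x):=f(e^{x_1},\ldots,e^{x_n})$ for $x\in\R^n$. There is a constant $C$ with
\begin{equation}\label{eq:trop}
C^{-1}e^{\psi(x)}\leq F(x)\leq Ce^{\psi(x)}.
\end{equation}
The Hessian of $F$ is positive definite, so $F$ has a unique critical point, its minimum. Rescaling the variables by positive numbers changes none of $c_d$, $P$, $V_f$. We may therefore assume that the minimum is at $x=0$. Put $T:=F(0)$.

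Let $\TT:=(\C^*)^n$ and $Y_w:=f^{-1}(w)$. By \cite[Corollaire 5.1]{Ver} there is a finite set $\Sigma\ni T$ such that $f:\TT\to\C$ is a locally trivial topological fibration over $\C\setminus\Sigma$. An isotopy of $\C$ supported in a disc in $\C\setminus \Sigma$ lifts to an isotopy of $\TT$. Hence the groups $H_n(\TT\setminus Y_w)$ and $H_n(\TT,Y_w)$ form local systems on $\C\setminus\Sigma$, and the intersection pairing
\[
\langle\ ,\ \rangle:H_n(\TT\setminus Y_w)\times H_n(\TT,Y_w)\to\Z
\]
is flat. In a disc $D\subset\C\setminus\Sigma$, parallel transport is given by the isomorphisms $H_n(\TT,Y_w)\to H_n(\TT,f^{-1}(D))$.

For flat sections $\gamma$ and $\Delta$ of the two local systems, the integrals
\[
I_\gamma(w):=\frac1{(2\pi i)^n}\int_\gamma\frac{\Omega}{w-f},\qquad V_\Delta(w):=\int_\Delta\Omega
\]
are holomorphic. If $\gamma$ is the Leray tube over $\partial\Delta$, the residue formula gives
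\begin{equation}\label{eq:leray}
I_\gamma=\pm(2\pi i)^{1-n}V_\Delta'.
\end{equation}
We use three cycles.
\begin{itemize}
\item The unit torus $\tau$. Since $|f|\leq T$ on $\tau$, it defines a class for all $|w|>T$, and $I_\tau(w)=\sum_dc_d(f)w^{-d-1}$.
\item The ball $\Delta^+_w:=\{y\in\R^n_{>0}\mid f\leq w\}$, for real $w>T$. We have $V_{\Delta^+}=V_f$. The pairing is oriented so that $\langle\tau,\Delta^+\rangle=1$.
\item The Leray tube $\delta$ over the sphere $\partial\Delta^+_w$.
\end{itemize}
The map $f$ is a submersion along each compact sphere $\partial\Delta_w^+$. So $\Delta^+$ and $\delta$ extend to continuous families of cycles over a complex neighborhood of $(T,\infty)$, even across points of $\Sigma$.

\subsection{Invariants of a sequence}\label{sec:recipe}

The following procedure will be applied to both classical and quantum periods. Given a sequence $(c_d)$, put
\[
\Pi(w):=\sum_{d\geq0}c_dw^{-d-1},\qquad T:=\limsup_d|c_d|^{1/d}.
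\]

\begin{defn}\label{defn:adm}
The sequence is \emph{admissible} if $0<T<\infty$ and the following hold.
\begin{enumerate}
\item[(A1)] $\Pi$ continues to a disc around $T$ slit along $(-\infty,T]$. On the slit,
\[
\Pi(w-i0)-\Pi(w+i0)=\frac{2\pi i}{(2\pi)^n}(T-w)^{n/2-1}a(w),
\]
where $n\geq2$ is an integer, $a$ is holomorphic at $T$, and $a(T)\neq0$.
\item[(A2)] The function
\[
V(w):=\int_T^w(s-T)^{n/2-1}a(s)\,ds
\]
continues analytically along $(T,\infty)$, and from there along every path that avoids some finite set $\Sigma\ni T$.
\item[(A3)] For each $k\geq1$ there is a number $\kappa_k$ with
\[
\big((L-1)M^kV\big)(w)=(\kappa_k+o(1))V(w)\qquad\text{as }w\to+\infty .
\]
\end{enumerate}
\end{defn}

In (A3) the base point is a large real number $w_0$. The loop $M$ is the circle $|w|=w_0$, run counterclockwise. The loop $L$ goes down the real axis to a point just to the right of $T$, passing slightly above any points of $\Sigma$. It then circles $T$ counterclockwise and returns the same way. In $LM^kV$ we continue along $M^k$ first. Enlarging $\Sigma$ changes nothing. Thus $n$, $V$ and the numbers $\kappa_k$ depend only on the sequence.

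\section{A Torelli theorem for classical periods}\label{sec:torelli}

\subsection{A normal form on the positive orthant}

\begin{lemma}\label{lem:morse}
There is a real-analytic diffeomorphism $x\mapsto u$ of $\R^n$ such that $F=T+|u|^2$ and $dx=J(u)\,du$ with $J>0$.
\end{lemma}

\begin{proof}
Put $F_s:=(1-s)(F-T)+s|x|^2$ for $s\in[0,1]$. Then $\nabla F_s=B_s(x)x$, where $B_s(x):=\int_0^1\on{Hess}F_s(rx)\,dr$ is analytic and positive definite. By Taylor's formula, $\partial_sF_s=\langle N(x)x,x\rangle$ for an analytic matrix $N$. The function $F_s$ is constant along the trajectories of the time-dependent analytic vector field $-B_s^{-1}Nx$. Since $F_s\geq\min(F-T,|x|^2)$, the trajectories stay bounded. The time-one map is the required diffeomorphism.
\end{proof}

Polar coordinates give
\begin{equation}\label{eq:Vprime}
V_f'(w)=(w-T)^{n/2-1}a(w),\qquad a(w):=\frac12\int_{S^{n-1}}J\big(\sqrt{w-T}\,\omega\big)\,d\omega .
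\end{equation}
The integral is even in the square root. So $a$ is analytic on $[T,\infty)$, and $a(T)>0$.

\subsection{The singularity of the period}

\begin{prop}\label{prop:jump}
The sequence $c_d(f)$ satisfies (A1) and (A2). The number $T$ is the minimum of $F$, the integer $n$ is the number of variables, and $V=V_f$.
\end{prop}

\begin{proof}
On $\tau$ we have $\on{Re}f\leq T$. Equality forces $y^m=1$ for all $m\in A$, hence $y=(1,\ldots,1)$, because $A$ generates $\Z^n$.

Near this point the $u_j$ extend to holomorphic coordinates, in which $f=T+\sum u_j^2$ and $\Omega=J(u)\,du$. In these coordinates $\tau$ is a graph $u=i\xi+\eta(\xi)$, with $\xi$ and $\eta$ real and $\eta=O(|\xi|^2)$. Multiply $\eta$ by a cutoff function with values in $[0,1]$ which vanishes near $0$. We have $\on{Re}\sum u_j^2=|\eta|^2-|\xi|^2$, so this deforms $\tau$ inside $\{\on{Re}f\leq T\}$ to a cycle
\begin{equation}\label{eq:tau}
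\{u=i\xi\mid|\xi|\leq r\}+\tau',\qquad\text{where }\max_{\tau'}\on{Re}f<T.
\end{equation}
The integral over $\tau'$ is holomorphic at $w=T$. Using polar coordinates on the disc, we get
\[
\Pi(w)=\frac1{(2\pi)^n}\int_{T-r^2}^T\frac{(T-s)^{n/2-1}a(s)}{w-s}\,ds+(\text{holomorphic at }T),
\]
with $a$ as in (\ref{eq:Vprime}). The jump of this Cauchy integral is the one in (A1). In particular $\Pi$ is singular at $T$, so $\limsup c_d^{1/d}=T$. Now (\ref{eq:Vprime}) gives $V=V_f$, and (A2) follows from $V_f=V_{\Delta^+}$.
\end{proof}

\subsection{Torelli theorem}

To go back from $V_f$ to the period, we use the Mellin transform
\[
Z_f(s):=\int_{\R^n}F(x)^{-s}\,dx=\int_T^\infty w^{-s}\,dV_f(w),\qquad\on{Re}s>0 .
\]
Meromorphic continuation of such integrals is well known; compare \cite{NP}.

\begin{lemma}\label{lem:zeta}
The function $Z_f$ continues meromorphically to $\C$, and for $d\geq0$
\[
\lim_{s\to-d}(s+d)^nZ_f(s)=n!\on{vol}(P^\circ)\,c_d(f).
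\]
\end{lemma}

\begin{proof}
Subdivide $\R^n$ into rational simplicial cones on which $\psi$ is linear. Let one cone be spanned by $v_1,\ldots,v_n\in\Z^n$, and put $\ell_j:=\psi(v_j)\in\Z_{>0}$. Substitute $x=-\sum_j(\log r_j)v_j$ with $r\in(0,1]^n$. Then $F=r^{-\ell}p(r)$, where $p$ is a polynomial with nonnegative coefficients and $p(0)>0$. The cone contributes
\[
|\det(v_j)|\int_{[0,1]^n}p(r)^{-s}\prod_jr_j^{s\ell_j-1}\,dr_j .
\]
The function $p^{-s}$ is smooth on the closed cube and entire in $s$. The distribution $r^{\lambda-1}$ on $[0,1]$ is meromorphic in $\lambda$. It has a simple pole at each integer $-j\leq0$, and the residue extracts the $j$-th Taylor coefficient at $0$. So the coefficient of $(s+d)^{-n}$ is $|\det(v_j)|/\prod_j\ell_j$ times the coefficient of $r^{d\ell}$ in $p^d$. That coefficient is $c_d(f)$. Finally, the numbers $|\det(v_j)|/\prod_j\ell_j$ add up to $n!\on{vol}(P^\circ)$.
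\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torelli}]
Proposition \ref{prop:jump} shows that (1) implies (2), and (3) clearly implies (2).

Assume (2). By (\ref{eq:Vprime}), the minima of $f$ and $g$ agree and $n=n'$. We also have $Z_f=Z_g$. Since $c_0=1$, Lemma \ref{lem:zeta} gives (1).

It remains to deduce (3). This is a global form of Vey's isochore Morse lemma \cite{Vey}, and we use Moser's method \cite{Mos}. Let $J_0$ and $J_1$ be the densities given by Lemma \ref{lem:morse} for $f$ and $g$. By (\ref{eq:Vprime}), the function $q:=J_1-J_0$ has mean zero on each sphere centered at $0$. For $\sigma\in SO(n)$, choose a skew-symmetric logarithm $A_\sigma$, bounded and measurable in $\sigma$. Using the Haar probability measure, put
\[
\zeta(u):=\int_{SO(n)}\int_0^1q(e^{sA_\sigma}u)\,A_\sigma u\,ds\,d\sigma .
\]
This vector field is tangent to the spheres. It is analytic, because $q$ extends holomorphically to an $SO(n)$-invariant neighborhood of any ball. Its divergence is
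\[
\int_{SO(n)}\int_0^1\frac{d}{ds}q(e^{sA_\sigma}u)\,ds\,d\sigma=\int_{SO(n)}q(\sigma u)\,d\sigma-q(u)=-q(u),
\]
since $SO(n)$ is transitive on spheres for $n\geq2$. Let $\phi_s$ be the flow of $\zeta/(J_0+sq)$. Then $\phi_s^*\big((J_0+sq)\,du\big)$ is independent of $s$. So $\phi_1$ preserves $|u|^2$ and pulls $J_1\,du$ back to $J_0\,du$. This proves (3).
\end{proof}

\section{Large $w$ limit}

By (\ref{eq:trop}), $V_f(w)$ is asymptotic to $\on{vol}(P^\circ)(\log w)^n$. So Proposition \ref{prop:jump} already shows that the period determines $\on{vol}(P^\circ)$. To count lattice points, we need the same estimate for every relative cycle.

\begin{prop}\label{prop:large}
Let $\Delta$ be any flat section of $H_n(\TT,Y_w)$ over a real ray $[w_0,\infty)$. As $w\to+\infty$,
\[
V_\Delta(w)=\langle\tau,\Delta\rangle\on{vol}(P^\circ)(\log w)^n+O\big((\log w)^{n-1}\big).
\]
\end{prop}

\begin{proof}
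We use the following facts about semi-algebraic sets \cite[Chapters 2 and 9]{BCR}. Pairs of such sets can be triangulated. A continuous semi-algebraic map to $\R$ is semi-algebraically trivial over some ray $[w_0,\infty)$, by Hardt's theorem. A semi-algebraic function of one variable grows at most polynomially. The finite fibers of a semi-algebraic map have bounded cardinality. We also use that smooth forms can be integrated over compact semi-algebraic chains, and that Stokes' formula holds \cite{Her}.

\emph{Step 1: representatives.} Enlarge $w_0$ and choose a semi-algebraic trivialization $H:Y_{w_0}\times[w_0,\infty)\to f^{-1}[w_0,\infty)$ which is the identity over $w_0$. Represent $\Delta$ at $w_0$ by a compact semi-algebraic chain $\Delta_{w_0}$. Adding the collar $H(\partial\Delta_{w_0}\times[w_0,w])$ gives a representative $\Delta_w$ at $w$.

The union $\Delta_\infty$ of the $\Delta_w$ is a finite integral combination of oriented semi-algebraic cells of dimension $n$. For large $w$ we have $|f|\leq w$ on $\Delta_w$. The maximum of $|y_j|^{\pm1}$ on $\Delta_w$ is a semi-algebraic function of $w$. Writing $y_j=e^{x_j+i\theta_j}$, we conclude that
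\begin{equation}\label{eq:box}
|x|\leq C\log w\qquad\text{on }\Delta_w .
\end{equation}

\emph{Step 2: terms involving an angle.} Expand $\Omega=\bigwedge_j(dx_j+i\,d\theta_j)$. For $I\subset\{1,\ldots,n\}$, the term containing exactly the $d\theta_j$ with $j\in I$ is pulled back along the semi-algebraic map
\[
y\mapsto\big((|y_j|)_{j\notin I},\ (y_j/|y_j|)_{j\in I}\big).
\]
The target has dimension $n$. So almost all fibers of this map on $\Delta_\infty$ are finite, of bounded cardinality. By the area formula and (\ref{eq:box}), the integral of this term over $\Delta_w$ is $O((\log w)^{n-|I|})$. Only $I=\emptyset$ can contribute to the leading order.

\emph{Step 3: the main term.} We have
\[
\int_{\Delta_w}dx_1\wedge\cdots\wedge dx_n=\int_{|x|\leq C\log w}N_w(x)\,dx,
\]
where $N_w(x)$ is the signed number of points of $\Delta_w$ on the compact torus $\tau_x:=\{|y_j|=e^{x_j}\}$. By Step 2, $N_w$ is bounded almost everywhere, uniformly in $w$.

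On $\tau_x$ we have $|f|\leq F(x)$. The set $\{F<w\}$ is convex and contains $0$. For $x$ in this set, $\tau_x$ is therefore homologous to $\tau$ in $\TT\setminus Y_w$, and $N_w(x)=\langle\tau,\Delta\rangle$.

Now fix a large constant $C'$. Suppose that $\psi(x)\geq\log w+C'$, and that $|\langle m-m',x\rangle|\geq C'$ for all distinct $m,m'\in A$. On $\tau_x$, one term of $f$ is then more than twice the sum of the absolute values of the others, and $|f|>w$. Hence $\tau_x$ misses $\Delta_w$ and $N_w(x)=0$.

The remaining points of the ball $|x|\leq C\log w$ lie in finitely many slabs of bounded width, or in a shell $|\psi(x)-\log w|\leq C''$. Their total volume is $O((\log w)^{n-1})$. By (\ref{eq:trop}), the volume of $\{F<w\}$ is $\on{vol}(P^\circ)(\log w)^n$ up to an error of the same order.
\end{proof}

\begin{cor}\label{cor:kappa}
The sequence $c_d(f)$ is admissible, and $\kappa_k=\big\langle L^{-1}\tau-\tau,\ M^k\Delta^+\big\rangle$.
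\end{cor}

\begin{proof}
Apply Proposition \ref{prop:large} to $\Delta^+$ and to $(L-1)M^k\Delta^+$. This gives (A3) with $\kappa_k=\langle\tau,(L-1)M^k\Delta^+\rangle$. The pairing is invariant under $L$.
\end{proof}

\section{The monodromy calculations}

\subsection{Monodromy around the minimum}

The next lemma is a case of the Picard--Lefschetz formula. We include the proof because the fiber $Y_T$ may have other singularities, including singularities at infinity.

\begin{lemma}\label{lem:PL}
$L^{-1}\tau-\tau=\pm\delta$.
\end{lemma}

\begin{proof}
The cycles $\tau$ and $\delta$ are flat along the part of $L$ that joins $w_0$ to $T+\epsilon$. So we may work on the circle $w=T+\epsilon e^{i\theta}$, using the representative (\ref{eq:tau}) and $\epsilon<r^2/4$.

Let $\chi$ be a cutoff function equal to $1$ on $[0,r/2]$ and to $0$ near $r$. Keep $\tau'$ fixed, and replace the disc by
\[
u=ie^{i\theta\chi(|\xi|)/2}\xi,\qquad|\xi|\leq r .
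\]
On this disc $f-T=-e^{i\theta\chi(|\xi|)}|\xi|^2$, which never equals $\epsilon e^{i\theta}$. So this family of cycles transports $\tau$. Taking $\theta$ from $0$ to $-2\pi$, we see that $L^{-1}\tau-\tau$ comes from $H_n(B\setminus Y_w)$, where $B$ is the coordinate ball $|u|<2r$.

By the Thom isomorphism this group is $H_{n-1}(B\cap Y_w)\cong\Z$, and it is generated by $\delta$. Thus $L^{-1}\tau-\tau=j\delta$ for an integer $j$. By (A1) and (\ref{eq:Vprime}), one turn around $T$ changes $\Pi(T+\epsilon)$ by a number of absolute value $(2\pi)^{1-n}V_f'(T+\epsilon)$. Comparing with (\ref{eq:leray}) gives $|j|=1$.
\end{proof}

\subsection{Monodromy around infinity}\label{sec:infinity}

\begin{prop}\label{prop:count}
For $k\geq1$, and with a sign independent of $k$,
\[
\langle\delta,M^k\Delta^+\rangle=\pm\#\{v\in\Z^n\mid\psi(v)=k\}.
\]
\end{prop}

\begin{proof}
Put $\varphi(x):=x/\max(1,\psi(x))$, and define
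\[
b:\R\times\R^n\to\TT,\qquad b(\theta,x):=\exp\big(x+i\theta\varphi(x)\big).
\]
Suppose $\psi(x)\geq1$, and put $t_m:=\psi(x)-\langle m,x\rangle\geq0$. Since $te^{-t}\leq1$, the estimate (\ref{eq:trop}) gives
\begin{equation}\label{eq:phase}
\big|f(b(\theta,x))-e^{i\theta}F(x)\big|\leq\sum_ma_me^{\psi(x)-t_m}\frac{|\theta|\,t_m}{\psi(x)}\leq\frac{C|\theta|F(x)}{\psi(x)}.
\end{equation}
Choose the base point $w_0=R$ so large that $\Sigma\subset\{|w|<R/2\}$, and that on $\{F\geq R/2\}$ we have $\psi\geq1$ and $C/\psi\leq1/(100k)$. Let $D_\theta$ be the open disc of radius $R/10$ around $Re^{i\theta}$.

\emph{Step 1: the cycle $M^k\Delta^+$.} Let $\Delta_\theta$ be the image of $\{F\leq R\}$ under $b(\theta,\cdot)$. For $0\leq\theta\leq2\pi k$, its boundary lies in $f^{-1}(D_\theta)$ by (\ref{eq:phase}). This is a continuous family with $\Delta_0=\Delta_R^+$. Hence $\Delta_{2\pi k}$ represents $M^k\Delta^+$ in $H_n(\TT,f^{-1}(D_0))$.

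\emph{Step 2: the cycle $\delta$.} Let
\[
K:=[-\tfrac12,\tfrac12]\times\{R/2\leq F\leq2R\}.
\]
By (\ref{eq:phase}), $f\circ b$ has nonzero imaginary part at every point of $K$ with $\theta\neq0$. The same is true throughout the linear homotopy from $f\circ b$ to $e^{i\theta}F(x)$. Thus $b(K)$ meets $Y_R$ only along $\partial\Delta_R^+$, and $f\circ b-R$ winds once around this sphere. So $b(\partial K)$ represents $\pm\delta$. By (\ref{eq:phase}) again, $b(\partial K)$ avoids $f^{-1}(D_0)$. We may therefore intersect it directly with $\Delta_{2\pi k}$.

\emph{Step 3: the intersection.} The chain $\Delta_{2\pi k}$ is the graph of
\[
2\pi k\varphi:\{F\leq R\}\to(\R/2\pi\Z)^n .
\]
So the intersection number counts, with local degrees, the points $(\theta,x)\in\partial K$ such that $F(x)\leq R$ and
\begin{equation}\label{eq:meet}
\Big(k-\frac{\theta}{2\pi}\Big)\frac{x}{\psi(x)}=v\qquad\text{for some }v\in\Z^n .
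\end{equation}
At such a point $k-\theta/2\pi=\psi(v)$ is an integer. Hence $\theta=0$ and $\psi(v)=k$, and the point lies in the interior of the inner wall $[-\frac12,\frac12]\times\{F=R/2\}$.

The hypersurface $\{F=R/2\}$ bounds a convex neighborhood of $0$. So the left side of (\ref{eq:meet}) maps the inner wall homeomorphically onto the shell $|\psi-k|\leq1/(4\pi)$. Each $v$ with $\psi(v)=k$ therefore occurs exactly once. The wall is connected, so all the local degrees agree, and their common sign does not depend on $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ehrhart}]
The function $\psi$ takes integer values on $\Z^n$, so the number of lattice points with $\psi(v)=k$ is $E_f(k)-E_f(k-1)$. Corollary \ref{cor:kappa}, Lemma \ref{lem:PL} and Proposition \ref{prop:count} now give (\ref{eq:main}). Consequently $E_f(k)=1+\sum_{j=1}^k|\kappa_j|$, and this depends only on the sequence $c_d(f)$.
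\end{proof}

\begin{ex}
Let $D\subset\mathbb P^n$ be the toric boundary, and let $r_0,\ldots,r_n$ be pairwise coprime. The polynomial
\[
f=y_1^{r_1}+\cdots+y_n^{r_n}+(y_1\cdots y_n)^{-r_0}
\]
is positive. Its nonzero period coefficients are $(\sum_id/r_i)!/\prod_i(d/r_i)!$, for $d$ divisible by all $r_i$. These are the regularized coefficients of the unit class in the $I$-function of the multi-root stack $\mathbb P^n_{D,\vec r}$ of \cite{TY}. From this sequence, formula (\ref{eq:main}) returns
\[
E_f(k)=h^0\Big(\mathbb P^n,\mathcal O\big(\textstyle\sum_i\lfloor k/r_i\rfloor\big)\Big),
\]
the anticanonical Hilbert function of the root stack.
\end{ex}

\begin{ex}\label{ex:sharp}
Let $f=y_2(1+y_1)+(1+y_1^{-1})/y_2$, a mirror of $\mathbb P^1\times\mathbb P^1$. Then $c_{2d}(f)=\binom{2d}{d}^2$, the odd coefficients vanish, and $E_f(1)=9$. Consider
\[
g_1=f(y_1^2,y_2),\qquad g_2=y_2(1-y_1)+(1+y_1)(1-y_1^{-2})/y_2 .
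\]
Both have the same period as $f$, because $(2\pm y_1^2\pm y_1^{-2})^d$, with equal signs, has constant term $\binom{2d}d$. However, $E_{g_1}(1)=E_{g_2}(1)=5$. The exponents of $g_1$ generate a proper sublattice. Those of $g_2$ generate $\Z^2$, but $g_2$ has negative coefficients. So neither hypothesis can be dropped.
\end{ex}

\section{Quantum periods and Hilbert series of Fano varieties}

\subsection{The Gamma conjecture}\label{sec:gamma}

Let $X$ be a Fano manifold of dimension $n$, and put $\nu:=n/2$. On $H^{\on{even}}(X,\C)$, with the Poincar\'e pairing $(\ ,\ )$, we use three operators:
\begin{itemize}
\item $\rho$ is cup product with $-K_X$;
\item $U$ is small quantum product with $-K_X$, with the Novikov variables set to $1$;
\item $\mu$ acts on $H^{2p}$ by $p-\nu$.
\end{itemize}
Then $U$ is self-adjoint and $\mu$ is skew-adjoint. By \cite[Section 2]{GGI}, the equation
\begin{equation}\label{eq:qde}
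z\partial_zs=(U/z-\mu)s
\end{equation}
has a canonical fundamental solution $S(z)z^{-\mu}z^\rho$. The operator $S$ is entire in $1/z$, with $S(\infty)=\on{id}$ and
\begin{equation}\label{eq:unitary}
(S(-z)\alpha,S(z)\beta)=(\alpha,\beta).
\end{equation}
Its entries are two-point descendant invariants. If we write
\[
G(t):=S(-1/t)[pt]=\sum_dG_dt^d,
\]
then the string equation gives $c_d(X)=d!\,(G_d,1)$.

Let $\widehat\Gamma:=\prod_j\Gamma(1+\lambda_j)$, where the $\lambda_j$ are the Chern roots of $T_X$. Assumption \ref{assu:gamma} provides the following \cite[Section 3]{GGI}.
\begin{itemize}
\item The spectral radius $T$ of $U$ is a simple eigenvalue. This is part of Property $\mathcal O$.
\item The solutions $s$ of (\ref{eq:qde}) for which $e^{T/z}s(z)$ grows at most polynomially in $1/z$ as $z\to0^+$ form a line. Gamma conjecture I says that this line is spanned by $S(z)z^{-\mu}z^\rho\widehat\Gamma$.
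\end{itemize}

\subsection{Computation using the quantum connection}

We pass from (\ref{eq:qde}) to its Laplace transform, as in \cite{Dub} and \cite{GGI}.

\begin{prop}\label{prop:gamma}
Under Assumption \ref{assu:gamma}, the sequence $c_d(X)$ is admissible, and the integer in (A1) is $\dim X$. Moreover
\[
\kappa_k=(-1)^n\big(h(k)-h(k-1)\big),\qquad\text{where }h(k):=h^0(X,-kK_X).
\]
\end{prop}

\begin{proof}
\emph{Step 1: the transformed equation.} Consider
\begin{equation}\label{eq:fuchs}
(w-U)\Phi'=(\nu-\mu)\Phi .
\end{equation}
Its finite singular points are the eigenvalues of $U$, and it is regular singular at $\infty$.

Let $e$ be an eigenvector of $U$ for $T$. The eigenvalue is simple, so $(e,e)\neq0$ and $e\star e$ is a multiple of $e$. Since $(e,e)=(e\star e,1)$, we get $(e,1)\neq0$. At $T$, the system (\ref{eq:fuchs}) has a simple pole. The residue has image $\C e$ and acts on $e$ by $\nu$, because $(\mu e,e)=0$. So it is diagonalizable with eigenvalues $\nu,0,\ldots,0$.

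By the local theory of simple poles, there is a solution
\[
\Phi_0=(w-T)^\nu\big(e+O(w-T)\big),
\]
where the second factor is holomorphic at $T$. Every solution near $T$ has the form
\begin{equation}\label{eq:local}
\begin{cases}
(\text{holomorphic})+c\,\Phi_0&\text{if $n$ is odd},\\
(\text{holomorphic})+c\,\Phi_0\log(w-T)&\text{if $n$ is even}.
\end{cases}
\end{equation}
The same holds when a constant vector is added to the right side of (\ref{eq:fuchs}). Indeed, adjoining a constant coordinate makes the system homogeneous and adds one zero eigenvalue to the rank one residue. By (\ref{eq:local}), there are numbers $\kappa_k$ with
\begin{equation}\label{eq:kappa}
(L-1)M^k\Phi_0=\kappa_k\Phi_0 .
\end{equation}

Integration by parts shows that $t^{1+\nu}\int_T^\infty e^{-tw}\Phi_0\,dw$ solves (\ref{eq:qde}) with $z=1/t$. Put $\Theta(z):=S(z)z^{\nu-\mu}z^\rho\widehat\Gamma$. By Gamma conjecture I, we can scale $e$ so that
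\begin{equation}\label{eq:laplace}
\Theta(1/t)=t\int_T^\infty e^{-tw}\Phi_0\,dw=\Gamma(\nu+1)\,t^{-\nu}e^{-Tt}\big(e+o(1)\big)\qquad(t\to+\infty).
\end{equation}

\emph{Step 2: admissibility.} Equation (\ref{eq:qde}) gives $(d+\nu-\mu)G_d=UG_{d-1}$. It follows that
\[
\Psi(w):=[pt]\log w-\sum_{d\geq1}(d-1)!\,G_dw^{-d}
\]
converges for large $|w|$ and satisfies $(w-U)\Psi'=(\nu-\mu)\Psi+[pt]$. So it converges for $|w|>T$. We have $\Pi=(\Psi',1)$, and $\Psi$ has the form (\ref{eq:local}) near $T$.

We claim that $c\neq0$. Otherwise the contour in $G(t)=\frac1{2\pi i}\oint e^{tw}\Psi'\,dw$ can be moved into a half-plane $\on{Re}w\leq T-\epsilon$. By (\ref{eq:laplace}), $(G(t),\Theta(1/t))$ then decays exponentially. But this pairing equals $t^{-n}$ by (\ref{eq:unitary}), a contradiction.

Since $c\neq0$ and $(e,1)\neq0$, condition (A1) holds, and $V$ is a nonzero multiple of $(\Phi_0,1)$. Conditions (A2) and (A3) follow, with the numbers $\kappa_k$ of (\ref{eq:kappa}).

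\emph{Step 3: Riemann--Roch.} Let $\Theta_k(t)$ be the continuation of $\Theta$ to $z=e^{(2k+1)\pi i}/t$. By (\ref{eq:unitary}) and the identity $\Gamma(1+\lambda)\Gamma(1-\lambda)=\pi\lambda/\sin\pi\lambda$,
\begin{equation}\label{eq:RR}
\big(\Theta_k(t),\Theta(1/t)\big)=(-t)^{-n}\int_Xe^{(2k+1)\pi iK_X}\prod_j\frac{\pi\lambda_j}{\sin\pi\lambda_j}=\Big(\frac{2\pi i}t\Big)^nh(k)
\end{equation}
for $k\geq0$. The last equality is Hirzebruch--Riemann--Roch together with Kodaira vanishing.

\emph{Step 4: the value of $\kappa_k$.} Rotating the contour in (\ref{eq:laplace}) gives
\[
\Theta_k(t)=-t\int_{C_k}e^{tw}\Phi_0\,dw .
\]
Here $C_k$ leaves $T$ to the right, follows a circle of radius slightly larger than $T$ through the angle $(2k+1)\pi$, and then runs to $-\infty$.

We can deform $C_0$ so that it starts along the upper side of the slit to the left of $T$, and afterwards stays in $\on{Re}w\leq T-\epsilon$. Hence
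\[
\Theta_0(t)=\Gamma(\nu+1)\,t^{-\nu}e^{Tt}\big(e^{\pi i\nu}e+o(1)\big).
\]
The contour $C_k-C_{k-1}$ comes in from $-\infty$, goes once around the circle, and returns to $-\infty$. Where it passes $T$, the branch of the integrand is $M^k\Phi_0$. Deform it so that it runs along both sides of the slit near $T$ and otherwise stays in $\on{Re}w\leq T-\epsilon$. By (\ref{eq:kappa}), the upper minus the lower boundary value of $M^k\Phi_0$ is $\kappa_k$ times the lower boundary value of $\Phi_0$. Hence
\[
\Theta_k(t)-\Theta_{k-1}(t)=\Gamma(\nu+1)\,t^{-\nu}e^{Tt}\big(\kappa_ke^{-\pi i\nu}e+o(1)\big).
\]
Pair both formulas with (\ref{eq:laplace}), divide, and let $t\to+\infty$. By (\ref{eq:RR}) and $h(0)=1$, we obtain $(-1)^n\kappa_k=h(k)-h(k-1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:toric}]
The integer $n$ and the numbers $\kappa_k$ depend only on the common sequence. Propositions \ref{prop:jump} and \ref{prop:gamma} show that $f$ has $\dim X$ variables. By Theorem \ref{thm:ehrhart} and Proposition \ref{prop:gamma},
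\[
E_f(k)-E_f(k-1)=\pm\big(h(k)-h(k-1)\big)
\]
for all $k\geq1$, with one sign. The left side is nonnegative and $h$ is eventually strictly increasing, so the sign is $+$. Finally, $E_f(0)=h(0)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fano}]
Suppose $X$ satisfies Assumption \ref{assu:mirror}. The number $\chi(-kK)$ is constant in a $\mathbb Q$-Gorenstein family. For $k\geq0$ it equals $h^0(-kK)$ on a klt Fano variety, by Kawamata--Viehweg vanishing. Hence
\[
h^0(X,-kK_X)=h^0(X_P,-kK_{X_P})=E_f(k).
\]
If both varieties satisfy Assumption \ref{assu:mirror}, the Hilbert functions agree by Theorem \ref{thm:ehrhart}. If both satisfy Assumption \ref{assu:gamma}, they agree by Proposition \ref{prop:gamma}. In the mixed case they agree by Theorem \ref{thm:toric}.

The growth of the Hilbert function gives the dimension and the degree. The Hilbert function also determines the quasi-polynomial $m\mapsto\chi(X,mK_X)$ on all of $\Z$. For a projective terminal threefold, this function determines the basket, by Fletcher's inversion of Reid's plurigenus formula \cite{Fl}.
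\end{proof}

\begin{thebibliography}{GHIKLS}

\bibitem[Ab]{Ab} M. Abouzaid, \emph{Homogeneous coordinate rings and mirror symmetry for toric varieties}, Geom. Topol. 10 (2006).

\bibitem[AGIS]{AGIS} M. Abouzaid, S. Ganatra, H. Iritani, N. Sheridan, \emph{The Gamma and Strominger--Yau--Zaslow conjectures: a tropical approach to periods}, Geom. Topol. 24 (2020).

\bibitem[ACC+]{ACC} M. Akhtar, T. Coates, A. Corti, L. Heuberger, A. Kasprzyk, A. Oneto, A. Petracci, T. Prince, K. Tveiten, \emph{Mirror symmetry and the classification of orbifold del Pezzo surfaces}, Proc. Amer. Math. Soc. 144 (2016).

\bibitem[ACGK]{ACGK} M. Akhtar, T. Coates, S. Galkin, A. Kasprzyk, \emph{Minkowski polynomials and mutations}, SIGMA 8 (2012).

\bibitem[BCR]{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[CCGGK]{CCGGK} T. Coates, A. Corti, S. Galkin, V. Golyshev, A. Kasprzyk, \emph{Mirror symmetry and Fano manifolds}, European Congress of Mathematics, Eur. Math. Soc., 2013.

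\bibitem[CKPT]{CKPT} T. Coates, A. Kasprzyk, G. Pitton, K. Tveiten, \emph{Maximally mutable Laurent polynomials}, Proc. R. Soc. A 477 (2021).

\bibitem[CKV]{CKV} T. Coates, A. Kasprzyk, S. Veneziale, \emph{Machine learning the dimension of a Fano variety}, Nat. Commun. 14 (2023).

\bibitem[Dub]{Dub} B. Dubrovin, \emph{Painlev\'e transcendents in two-dimensional topological field theory}, The Painlev\'e property, Springer, 1999.

\bibitem[ES]{ES} C. van Enckevort, D. van Straten, \emph{Monodromy calculations of fourth order equations of Calabi--Yau type}, Mirror symmetry V, Amer. Math. Soc., 2006.

\bibitem[Fl]{Fl} A. R. Fletcher, \emph{Inverting Reid's exact plurigenera formula}, Math. Ann. 284 (1989).

\bibitem[Gal]{Gal} S. Galkin, \emph{The conifold point}, arXiv:1404.7388.

\bibitem[GGI]{GGI} S. Galkin, V. Golyshev, H. Iritani, \emph{Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures}, Duke Math. J. 165 (2016).

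\bibitem[GHIKLS]{GHIKLS} S. Galkin, J. Hu, H. Iritani, H.-Z. Ke, C. Li, Z. Su, \emph{Revisiting Gamma conjecture I: counterexamples and modifications}, arXiv:2405.16979.

\bibitem[GI]{GI} S. Galkin, H. Iritani, \emph{Gamma conjecture via mirror symmetry}, Adv. Stud. Pure Math. 83 (2019).

\bibitem[Giv]{Giv} A. Givental, \emph{A mirror theorem for toric complete intersections}, Progr. Math. 160, Birkh\"auser, 1998.

\bibitem[GZ]{GZ} V. Golyshev, D. Zagier, \emph{Proof of the gamma conjecture for Fano 3-folds of Picard rank 1}, Izv. Math. 80 (2016).

\bibitem[Her]{Her} M. Herrera, \emph{Integration on a semianalytic set}, Bull. Soc. Math. France 94 (1966).

\bibitem[ILP]{ILP} N. Ilten, J. Lewis, V. Przyjalkowski, \emph{Toric degenerations of Fano threefolds giving weak Landau--Ginzburg models}, J. Algebra 374 (2013).

\bibitem[Ir]{Ir} H. Iritani, \emph{An integral structure in quantum cohomology and mirror symmetry for toric orbifolds}, Adv. Math. 222 (2009).

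\bibitem[Joh]{Joh} S. Johnston, \emph{Quantum periods, toric degenerations and intrinsic mirror symmetry}, preprint, 2025.

\bibitem[LKH]{LKH} J. Lu, H.-Z. Ke, J. Hu, \emph{Exponential concentration for quantum periods via mirror symmetry}, arXiv:2605.16051.

\bibitem[Mos]{Mos} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965).

\bibitem[NP]{NP} L. Nilsson, M. Passare, \emph{Mellin transforms of multivariate rational functions}, J. Geom. Anal. 23 (2013).

\bibitem[Prz]{Prz} V. Przyjalkowski, \emph{Toric Landau--Ginzburg models}, Russian Math. Surveys 73 (2018).

\bibitem[TY]{TY} H.-H. Tseng, F. You, \emph{A mirror theorem for multi-root stacks and applications}, Selecta Math. (N.S.) 29 (2023).

\bibitem[Ver]{Ver} J.-L. Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976).

\bibitem[Vey]{Vey} J. Vey, \emph{Sur le lemme de Morse}, Invent. Math. 40 (1977).

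\end{thebibliography}

\end{document}
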